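# The van der Waals transition at finite range for classical and quantum hard spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a first-order phase transition for particles in $\mathbb R^d$, $d\ge2$, whose pair potential is a hard core plus an attraction of large but finite range. This includes the square-well fluid. The coexisting densities are close to those given by the van der Waals–Maxwell construction. The result holds for classical particles, bosons and fermions. The proof uses no cluster expansion, reflection positivity or decay of correlations.

## 1. Introduction

### 1.1 The problem and previous results

Kac, Uhlenbeck and Hemmer [KUH] and Lebowitz and Penrose [LP] derived the van der Waals transition for hard cores with an attraction of range $\gamma^{-1}$, in the limit $\gamma\to0$. Whether it occurs at any $\gamma>0$ in dimensions $d\ge 2$ has remained open. Lebowitz, Mazel and Presutti [LMP] posed the problem of proving a liquid–vapor transition for "any kind of reasonable potential, say Lennard-Jones or hard core plus attractive square well". The problem is restated as open in [HJLP] and [DR].

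The best previous results are these.

* Ruelle [R2] treated the Widom–Rowlinson model, which has a symmetry between two species. Johansson [J] treated slowly decaying pair potentials in one dimension.
* [LMP] proved the transition with the hard core replaced by a long-range four-body repulsion. A small hard core can be added if the four-body term is kept [PT].
* Baffioni, Kuna, Merola and Presutti [BKMP] treated the quantum four-body model with Boltzmann statistics.
* He, Jauslin, Lebowitz and Peled [HJLP] treated a boxed model. Space is divided into cubes, the attraction depends only on the cubes occupied, and the hard core does not act between different cubes.
* Dereudre and Renaud-Chan [DR] treated "saturated" many-body interactions.

We prove the transition for the unmodified pair potential.

### 1.2 Results

Fix $d\ge2$, $\alpha>0$ and even measurable functions $v,J:\mathbb R^d\to\mathbb R$. Assume that $J\ge0$ is continuous almost everywhere, that $\int J=1$, and that for some $\varepsilon_0>0$,
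$$|v(\xi)|+J(\xi)\le C(1+|\xi|)^{-d-1-\varepsilon_0}.\tag{1}$$
The pair potential is
$$u_\gamma(\xi)=\begin{cases}+\infty,&|\xi|<1,\\ v(\xi)-\alpha\gamma^dJ(\gamma\xi),&|\xi|\ge1.\end{cases}$$

A configuration is *admissible* if all its distances are at least $1$. Write $\mathcal U$ for its energy, $N$ for its particle number, and $\beta=1/T$. The partition function in a cube is
$$\Xi=\int e^{-\beta(\mathcal U-\lambda N)}d\omega\qquad\text{or}\qquad \Xi=\operatorname{Tr}e^{-\beta(\mathcal K+\mathcal U-\lambda N)} .$$
In the classical case, $d\omega=\sum_N d\xi_1\cdots d\xi_N/N!$. In the quantum case, $\mathcal K$ is given by the form $\hbar^2\int|\nabla\psi|^2$. Its domain consists of the symmetric (Bose) or antisymmetric (Fermi) $H^1_0$ functions that vanish almost everywhere on non-admissible configurations.

Let $P_\gamma(T,\lambda)$ be the infinite-volume limit of $T\log\Xi/\text{volume}$. Let $P^{\rm ref}$ be the same pressure with $\alpha=0$, and let
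$$f_T(\rho)=\sup_\lambda\big(\lambda\rho-P^{\rm ref}(T,\lambda)\big).$$
In the classical case, $P^{\rm ref}$ extends continuously to $T=0$ (Section 2), which defines $f_0$.

Call $(T_*,\lambda_*)$ a *simple van der Waals point* if $f_{T_*}(\rho)-\frac\alpha2\rho^2-\lambda_*\rho$ has exactly two minimizers $\rho_-<\rho_+$. This is Maxwell's double tangent.

**Theorem 1.** *Let $(T_*,\lambda_*)$ be a simple van der Waals point, with $T_*\ge0$ in the classical case and $T_*>0$ in the Bose and Fermi cases. For every $\eta>0$ there is $\varepsilon>0$ with the following property. If $0<\gamma<\varepsilon$, $T>0$ and $|T-T_*|<\varepsilon$, then there is $\lambda_\gamma$ with $|\lambda_\gamma-\lambda_*|\le\eta$ at which the one-sided derivatives satisfy*
$$|\partial_\lambda^\pm P_\gamma(T,\lambda_\gamma)-\rho_\pm|\le\eta .$$
*In the classical case, there are two translation-invariant Gibbs measures at $(T,\lambda_\gamma)$ with densities $\partial^\pm_\lambda P_\gamma(T,\lambda_\gamma)$.*

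Say that there is a *transition* at $T$ if $P_\gamma(T,\cdot)$ is not everywhere differentiable.

**Corollary 2.**

(a) *Consider classical hard spheres with the square well $u(\xi)=-1$ for $1\le|\xi|\le R$ and $u(\xi)=0$ for $|\xi|>R$. There are $R_0,c_0>0$ such that there is a transition for every $R\ge R_0$ and every $0<T\le c_0R^d$.*

(b) *For each of the three statistics, each $v$ and each $T>0$, the function $f_T-\frac\alpha2\rho^2$ is non-convex for all large $\alpha$. For all but countably many $\alpha$ at which it is non-convex, there is a transition for all small $\gamma>0$.*

(c) *For classical particles with $v=0$ and fixed $\alpha$, the same conclusion holds for all but countably many $T$ at which $f_T-\frac\alpha2\rho^2$ is non-convex.*

What we prove is a jump in density. We do not determine whether the dense phase is a fluid or a crystal. The range must be large, so the pure Lennard-Jones potential is not covered.

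### 1.3 Method

We use the central idea of [BKMP], which goes back to [LMP]: run a Peierls argument around mean-field theory. A contour costs a definite amount of nonlocal free energy. The regions it separates are given the constant boundary densities $\rho_\pm$. One must then show that their surface corrections to the pressure are smaller than the cost of the contour.

In [BKMP] this last step rests on Dobrushin uniqueness, which is unavailable for dense hard spheres. We replace it with two arguments.

1. Proposition 7 bounds the surface correction for a region of any shape, by applying a Shearer-type inequality to the translates of its complement. Such inequalities for partition functions are known; see, for example, [BBBB].
2. Section 6 cuts only along contours above a size chosen from the configuration. This replaces the Pirogov–Sinai induction.

We conclude by excluding intermediate densities, as in forbidden-gap arguments [BK].

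## 2. Four inequalities for partition functions

Let $\ell,n\ge3$ be integers and $\Lambda=(\mathbb Z/n\mathbb Z)^d$. Identify $x\in\Lambda$ with the *cell* $\ell x+[0,\ell)^d$ of the torus $\mathbb R^d/n\ell\mathbb Z^d$. The *shell* of a cell consists of its points within distance $1$ of its boundary. Two cells *touch* if their closures meet. For $A\subset\Lambda$, let $q(A)$ count the cells of $A$ touching $A^c$ together with the cells of $A^c$ touching $A$.

Let $\rho_x$ be the number of particles in $x$ divided by $\ell^d$, and put $M_B=\sum_{x\in B}\rho_x$ and $M=M_\Lambda$. The hard core gives $\rho_x\le\bar\rho$, where $\bar\rho$ depends only on $d$. A shell contains at most $C\ell^{d-1}$ particles.

Put $\tau=\beta\ell^d$. For a bounded function $\Phi$ of admissible configurations in $B\subset\Lambda$, define
$$\mathsf P_B(\Phi)=\frac1\tau\log\int_{\rm adm}e^{-\tau\Phi}d\omega\qquad\text{or}\qquad \mathsf P_B(\Phi)=\frac1\tau\log\operatorname{Tr}e^{-\beta\mathcal K_B-\tau\Phi}.$$
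Here $\mathcal K_B$ is the hard-core kinetic energy in the interior of the union of the cells of $B$, with Neumann conditions ($H^1$ in place of $H^1_0$). For $B=\Lambda$, let $\mu_\Phi$ be the law of the particle positions in the corresponding Gibbs state.

Call $\Phi$ *$\epsilon$-tame* if deleting any set of particles from the shell of one cell changes it by at most $\epsilon$.

**Lemma 3.** *The following hold, with $C$ depending only on $d$, $\hbar$ and an upper bound for $T$.*

**(Jensen)** *$\mathsf P_B$ is decreasing, $\mathsf P_B(\Phi+c)=\mathsf P_B(\Phi)-c$, and $\mathsf P_\Lambda(\Phi+\Psi)\ge\mathsf P_\Lambda(\Phi)-\mu_\Phi(\Psi)$.*

**(Cutting and gluing)** *Let $B$ be the disjoint union of sets $B_i$, and let $\Phi_i$ be an $\epsilon$-tame function of the configuration in $B_i$. Suppose $q$ cells of $B$ touch a cell of a different $B_j$. Then*
$$0\le\sum_i\mathsf P_{B_i}(\Phi_i)-\mathsf P_B\Big(\sum_i\Phi_i\Big)\le(\epsilon+C/\ell)\,q .$$

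**(Averaging)** *If $B\neq\emptyset$ and $\Phi_z$ is the translate of $\Phi$ to $B+z$, then*
$$\mathsf P_B(\Phi)\ge\frac{|B|}{|\Lambda|}\,\mathsf P_\Lambda(\bar\Phi),\qquad\bar\Phi=\frac1{|B|}\sum_{z\in\Lambda}\Phi_z .$$

**(Chebyshev)** *Suppose $G=g((\rho_x)_x)+c_1M_A+c_2M_{A^c}$ is nonpositive on an event $E$. Suppose $g$ is $L_x$-Lipschitz in $\rho_x$, with $L_x\le L$ and $|c_1-c_2|\le L$. Then*
$$\tau^{-1}\log\mu_\Phi(E)\le\mathsf P_\Lambda(\Phi+G)-\mathsf P_\Lambda(\Phi)+\mathcal R .$$
*Here $\mathcal R=0$ in the classical case, and $\mathcal R=C(1+\beta^2L)\ell^{-1}\big(\sum_xL_x+Lq(A)\big)$ in the quantum case.*

*Proof in the classical case.* The Jensen and Chebyshev statements are immediate. Cutting, which is the left inequality, drops the hard core between different $B_i$.

For gluing, delete all particles in the shells of the $q$ touching cells. This changes $\sum\Phi_i$ by at most $\epsilon q$. The configurations in these shells have total $d\omega$-mass at most $\exp(2d\ell^{d-1}q)$. After the deletion, any union of admissible configurations in the $B_i$ is admissible.

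For averaging we use Finner's inequality [F]. On a product of finite measure spaces, suppose $F_z\ge0$ depends only on the coordinates in $B_z$, and each coordinate lies in exactly $b$ of the sets $B_z$. Then
$$\int\prod_zF_z^{1/b}\le\prod_z\Big(\int_{B_z}F_z\Big)^{1/b}.$$
Take $B_z=B+z$, $b=|B|$ and $F_z=1_{\{\text{admissible in }B+z\}}e^{-\tau\Phi_z}$. The integrand on the left equals $e^{-\tau\bar\Phi}$ on admissible configurations. ∎

The quantum case is proved in Section 8. All other arguments apply to the three statistics at once.

**The reference pressure.** Let $V_x$ be the $v$-energy of the particles in cell $x$, and put $p_\ell(T,\lambda)=\mathsf P_{\{x\}}(\ell^{-d}V_x-\lambda\rho_x)$. By (1), the $v$-interaction of a cell with all other cells is $O(\ell^{d-1})$. Cutting and gluing a cube of $k^d$ cells therefore gives
$$|p_{k\ell}-p_\ell|\le C(1+|\lambda|)/\ell.$$
Comparing $p_\ell$ and $p_{\ell'}$ with $p_{\ell\ell'}$ shows that $p_\ell$ converges, uniformly for bounded $T$. The limit is $P^{\rm ref}$, since Section 8 shows that Dirichlet and Neumann conditions give the same limit. The same argument gives the existence of $P_\gamma$.

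Each $p_\ell$ is continuous in $T>0$. In the classical case it also converges as $T\to0$, to an essential supremum. Hence, for each $\lambda$,
$$p_\ell(T,\lambda)\to P^{\rm ref}(T_*,\lambda)\qquad(\ell\to\infty,\ T\to T_*).\tag{2}$$

## 3. The mean-field description

Choose
$$\ell=\lceil\gamma^{-3/4}\rceil,\qquad m=(\gamma\ell)^{-1},\qquad r=\lceil\gamma^{-1/2}\rceil,$$
so that $1\ll m\ll r\ll\ell$. Let $n$ be odd, with $n>4r$ and $2^{(n-1)/2}\ge n^d$. Represent differences $z\in\Lambda$ by vectors with sup norm $\|z\|<n/2$. Distances between cells are measured in this norm.

From now on, **$o(1)$ denotes a quantity that tends to zero as $(\gamma,T)\to(0,T_*)$, uniformly in $n$, in subsets of $\Lambda$ and in configurations.** Constants $C$ are uniform in the same sense.

### 3.1 One cell

Write $f=f_{T_*}$. This function is convex, lower semicontinuous and infinite outside $[0,\bar\rho]$. Define
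$$W(\rho)=f(\rho)-\tfrac\alpha2\rho^2-\lambda_*\rho+p_*,\qquad h_x=\ell^{-d}V_x-\tfrac\alpha2\rho_x^2-\lambda_*\rho_x+p_*,$$
with $p_*$ chosen so that $\min W=0$. Then $W$ vanishes exactly at $\rho_\pm$, and its restriction to $[\rho_-,\rho_+]$ is continuous.

Call $a$ *exposed* if it is the unique minimizer of $f(\rho)-\lambda\rho$ for some $\lambda$. Every local minimizer $a$ of $W$ plus a linear function, with $W(a)<\infty$, is exposed. Indeed, for a suitable $\lambda$ and all $\rho$ near $a$,
$$f(\rho)-\lambda\rho\ge f(a)-\lambda a+\tfrac\alpha2(\rho-a)^2,$$
and $f$ is convex. In particular, $\rho_\pm$ are exposed.

**Lemma 4.** *For a fixed continuous function $g$ and a fixed exposed point $a$,*
$$-W(a)-g(a)-o(1)\le\mathsf P_{\{x\}}(h_x+g(\rho_x))\le-\min(W+g)+o(1).$$

*Proof.* Let $f_\ell(\rho)$ be the canonical free energy per volume of the reference system in one cell. There are $O(\ell^d)$ possible particle numbers, so
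$$\mathsf P_{\{x\}}(h_x+g)=-\min_\rho\big(f_\ell(\rho)-\tfrac\alpha2\rho^2-\lambda_*\rho+p_*+g(\rho)\big)+o(1).$$
For every $\lambda$ we have $f_\ell(\rho)\ge\lambda\rho-p_\ell(T,\lambda)$. By (2), $\liminf f_\ell(\rho_\ell)\ge f(\rho)$ whenever $\rho_\ell\to\rho$. Compactness now gives the upper bound.

For the lower bound, let $\lambda$ expose $a$ and let $a_\ell$ minimize $f_\ell(\rho)-\lambda\rho$. The minimum converges to $-P^{\rm ref}(T_*,\lambda)=f(a)-\lambda a$. Every limit point of $a_\ell$ therefore minimizes $f(\rho)-\lambda\rho$. Hence $a_\ell\to a$ and $f_\ell(a_\ell)\to f(a)$. ∎

### 3.2 The Hamiltonian on the torus

For $\xi,\xi'\in[0,\ell)^d$, particles at $\ell x+\xi$ and $\ell y+\xi'$ interact through $u_\gamma(\ell z+\xi'-\xi)$, where $z$ represents $y-x$. Put
$$J_z=1_{\{\|z\|\le r\}}\int_{(z+[-\frac12,\frac12]^d)/m}J .$$
Then $J_z=J_{-z}$ and $1-o(1)\le\sum_zJ_z\le1$.

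**Lemma 5.** *For $\lambda=\lambda_*+t$ there is an exact identity $\ell^{-d}(\mathcal U-\lambda N)+p_*|\Lambda|=H_\Lambda-tM$, where*
$$H_B=\sum_{x\in B}h_x+\sum_{\{x,y\}\subset B}\Big[\tfrac\alpha2J_{x-y}(\rho_x-\rho_y)^2+\psi_{xy}\Big].$$
*The second sum includes $x=y$. The terms $\psi_{xy}$ are translation covariant and depend only on cells $x,y$. They satisfy $|\psi_{xy}|\le e(x-y)$, with*
$$\sum_ze(z)(1+\|z\|/m)=o(1).\tag{3}$$

*Proof.* Use the identity
$$-\tfrac\alpha2\sum_{x,y}J_{x-y}\rho_x\rho_y=\tfrac\alpha2\sum_{\{x,y\}}J_{x-y}(\rho_x-\rho_y)^2-\tfrac\alpha2\Big(\sum_zJ_z\Big)\sum_x\rho_x^2,$$
and put all remainders into $\psi$. There are three kinds.

* The diagonal remainder is $O(m^{-d})+O(1-\sum J_z)$.
* The $v$-interaction between distinct cells contributes at most $C\ell^{-1}\|z\|^{-d-1-\varepsilon_0}$.
* The remainder from $J$ is at most $Cm^{-d}$ times the oscillation of $J$ on $(z+[-1,1]^d)/m$. If $\|z\|>r$, replace the oscillation by the supremum.

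The first two contribute $o(1)$ to (3). The contribution of the third is the integral of a step function. This function tends to zero at continuity points of $J$ and is dominated by $C(1+|\xi|)^{-d-\varepsilon_0}$, so its integral tends to zero. ∎

Write $H=H_\Lambda$, and call the terms $\frac\alpha2J_{x-y}(\rho_x-\rho_y)^2$ *gradient terms*. Put $K=\alpha\bar\rho$. The function $\frac\alpha2(\rho-\rho')^2$ is $K$-Lipschitz in each variable on $[0,\bar\rho]^2$.

Deleting shell particles changes $\rho_x$ and $h_x$ by $O(1/\ell)$. Thus $H_B$ is $o(1)$-tame. This remains true after omitting terms, or after adding functions that are $C$-Lipschitz in each $\rho_x$. All functions to which we apply gluing have this form.

Define the perimeter
$$\operatorname{Per}A=\sum_{x\in A,\,y\notin A}J_{x-y}=\sum_zJ_z\,\partial_A(z),\qquad\partial_A(z)=\#\{x\in A:x+z\notin A\}.$$

**Lemma 6.** *We have $q(A)\le C\operatorname{Per}A$ and $\sum_ze(z)\partial_A(z)\le o(1)\operatorname{Per}A$.*

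*Proof.* The function $\partial_A(z)=\frac12|A\triangle(A+z)|$ is even and subadditive. The function $J$ has a positive lower bound on some ball. So there is $c'>0$ with $\sum_y\min(J_y,J_{y+z})\ge c'$ whenever $\|z\|\le c'm$.

Multiply $\partial_A(z)\le\partial_A(y)+\partial_A(y+z)$ by this minimum and sum over $y$. This gives $c'\partial_A(z)\le2\operatorname{Per}A$ for such $z$. Subadditivity then gives $\partial_A(z)\le C(1+\|z\|/m)\operatorname{Per}A$ for all $z$. Both claims follow, the second by (3). ∎

### 3.3 Two chemical potentials

Put
$$p(t)=|\Lambda|^{-1}\mathsf P_\Lambda(H-tM),\qquad\mu_t=\mu_{H-tM}.$$
The function $p$ is smooth and convex, and $p'(t)=\mu_t(\rho_x)$ for every $x$.

Drop the gradient terms, cut into single cells and apply Lemma 4. For fixed Lipschitz $g$, this gives
$$|\Lambda|^{-1}\mathsf P_\Lambda\Big(H-\sum_xg(\rho_x)\Big)\le\max(g-W)+o(1).\tag{4}$$
For either sign, the gradient terms sum to at most $K\sum_x|\rho_x-\rho_\pm|$. Gluing single cells and applying Lemma 4 gives, for fixed $t$,
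$$p(t)\ge t\rho_\pm-o(1).\tag{5}$$
In particular, $p(0)=o(1)$.

Let $\operatorname{dist}(\rho)=\min_\pm|\rho-\rho_\pm|$. Jensen's inequality and (4), with $g=\epsilon\operatorname{dist}$, give for fixed $\epsilon>0$
$$\mu_t(\operatorname{dist}(\rho_x))\le\max(\operatorname{dist}-W/\epsilon)+\frac{2\bar\rho|t|+o(1)}\epsilon .$$
The maximum tends to zero as $\epsilon\to0$, by lower semicontinuity of $W$. Therefore
$$\mu_t(\operatorname{dist}(\rho_x))\to0\quad\text{as }(\gamma,T,t)\to(0,T_*,0),\text{ uniformly in }n.\tag{6}$$

Put $\Delta=\rho_+-\rho_-$. It suffices to prove Theorem 1 for small $\eta$. Fix
$$0<\eta<\min\big(\Delta/4,\ c/(8K)\big),$$
where $c$ is defined in Section 5 and depends only on $W$ and $\alpha$.

By (5) and convexity, for each fixed $t>0$ we eventually have $p'(t)>\rho_+-\eta$ and $p'(-t)<\rho_-+\eta$. Hence there are $t_-<t_+$, depending on $n$, such that
$$p'(t_\pm)=\rho_\pm\mp\eta,\qquad t_\pm=o(1).\tag{7}$$
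We have $|\rho-\rho_+|\le\rho_+-\rho+2\operatorname{dist}(\rho)$, and symmetrically for $\rho_-$. So (6) gives
$$\mu_{t_\pm}(|\rho_x-\rho_\pm|)\le\eta+o(1).\tag{8}$$
Our aim is to prove that $t_+-t_-\to0$ as $n\to\infty$, with $\gamma$ and $T$ fixed.

## 4. The surface correction

The Hamiltonian in $A$ with constant boundary density $s\in[0,\bar\rho]$ is
$$H_A^s=H_A+\tfrac\alpha2\sum_{x\in A,\,y\notin A}J_{x-y}(\rho_x-s)^2 .$$

**Proposition 7.** *For every $A\subset\Lambda$, uniformly in $s$ and $|t|\le1$,*
$$\mathsf P_A(H_A^s-tM_A)\le|A|\,p(t)+\big(K\mu_t(|\rho_x-s|)+o(1)\big)\operatorname{Per}A .$$

*Proof.* We may assume that $B=A^c$ is nonempty. Define
$$\Phi=H_B-tM_B+K\sum_{y\in B,\,x\notin B}J_{x-y}|\rho_y-s| .$$
For $x\in A$ and $y\in B$ we have $\frac\alpha2(\rho_x-\rho_y)^2\le\frac\alpha2(\rho_x-s)^2+K|\rho_y-s|$. By Lemma 6,
$$H-tM\le(H_A^s-tM_A)+\Phi+o(1)\operatorname{Per}A .$$
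Gluing $A$ to $B$ gives
$$|\Lambda|\,p(t)\ge\mathsf P_A(H_A^s-tM_A)+\mathsf P_B(\Phi)-o(1)\operatorname{Per}A.\tag{9}$$

Now average $\Phi$ over translations. Each cell belongs to $|B|$ translates of $B$. Each pair $\{x,x+z\}$ belongs to $|B|-\partial_B(z)$ translates, and $\partial_B=\partial_A$. Since the gradient terms are nonnegative,
$$\bar\Phi\le H-tM+\frac1{|B|}\Big(|\Lambda|\sum_ze(z)\partial_A(z)+K\operatorname{Per}A\sum_y|\rho_y-s|\Big).$$
Averaging, Jensen's inequality and Lemma 6 yield
$$\mathsf P_B(\Phi)\ge|B|\,p(t)-\big(K\mu_t(|\rho_x-s|)+o(1)\big)\operatorname{Per}A .$$
Substitute this into (9). ∎

For $t\in[t_-,t_+]$, set
$$\Phi_A^\pm=H_A^{\rho_\pm}-t_\pm M_A+(t_\pm-t)(\rho_\pm\mp\eta)|A| .$$
Convexity gives $p(t_\pm)+(t-t_\pm)p'(t_\pm)\le p(t)$. Applying Proposition 7 at $t_\pm$, with (7) and (8), we obtain for both signs
$$\mathsf P_A(\Phi_A^\pm)\le|A|\,p(t)+(K\eta+o(1))\operatorname{Per}A.\tag{10}$$
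The volume term here is the exact pressure $p(t)$.

## 5. The Peierls bound

Let $\rho_c=(\rho_-+\rho_+)/2$ and $w=\min\{W(\rho):|\rho-\rho_c|\le\Delta/4\}>0$. For $\delta>0$, choose

* $a_+$ minimizing $W(\rho)+\alpha\delta\rho$ on $[\rho_c,\rho_+]$;
* $a_-$ minimizing $W(\rho)-\alpha\delta\rho$ on $[\rho_-,\rho_c]$.

Then $W(a_\pm)\le\alpha\delta\Delta$, so $a_\pm\to\rho_\pm$ as $\delta\to0$. Put $b_\pm=a_\pm\mp\delta$ and $\zeta=\max_\pm|b_\pm-\rho_\pm|\ge\delta$. Fix $\delta$ so small that
$$\zeta\le\Delta/8,\qquad\alpha\delta\Delta+\alpha\delta^2+\alpha\zeta^2\le w,\tag{11}$$
and set $c=\alpha\delta^2/4$. Each $a_\pm$ is either $\rho_\pm$ or an interior minimizer, so it is exposed.

Fix a Lipschitz function $\widetilde W\le W$ with $\widetilde W\ge W-c$ on $[\rho_-,\rho_+]$. One exists because $W1_{[\rho_-,\rho_+]}$ is continuous.

Give cell $x$ the sign $\sigma_x=+$ if $\rho_x\ge\rho_c$, and $\sigma_x=-$ otherwise. Call it *intermediate* if $b_-<\rho_x<b_+$. For $A,D\subset\Lambda$, let $E(A,D)$ be the event that the following two conditions hold.

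(i) If $x$ is within distance $r$ of $D$, or within distance $r$ of both $A$ and $A^c$, then $\sigma_x=+$ exactly when $x\in A$, and $x$ is intermediate exactly when $x\in D$.

(ii) $M_A\ge(\rho_+-\eta)|A|$ and $M_{A^c}\le(\rho_-+\eta)|A^c|$.

**Proposition 8.** *If $(\gamma,T)$ is close enough to $(0,T_*)$, then for all $A,D$ and all $t\in[t_-,t_+]$,*
$$\mu_t(E(A,D))\le e^{-c\tau S/2},\qquad S=\operatorname{Per}A+|D| .$$

*Proof.* Let $Q(\rho)$ be the sum of all gradient terms. Obtain $Q^A(\rho)$ from it by replacing $(\rho_x-\rho_y)^2$ with $(\rho_x-\rho_+)^2+(\rho_y-\rho_-)^2$ whenever $x\in A$ and $y\notin A$.

Put $a_x=a_+$ on $A$ and $a_x=a_-$ on $A^c$. Let $\tilde\rho_x=a_x$ on $D$ and $\tilde\rho_x=\rho_x$ elsewhere. Define
$$X=Q(\rho)-Q^A(\tilde\rho)+\sum_{x\in D}\big(\widetilde W(\rho_x)-W(a_x)\big).$$

**Step 1: $X\ge cS$ on $E(A,D)$.** Only pairs at distance at most $r$ that meet $D$ or cross from $A$ to $A^c$ contribute. Condition (i) applies to both cells of every such pair. Call $x\in D$ *deep* if $|\rho_x-\rho_c|<\Delta/4$, and let $D_0$ be the set of deep cells.

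*Pairs on the same side.* Suppose $x,y\in A$ and $x\in D$. If $y\in D$, then $\tilde\rho_x=\tilde\rho_y$. Otherwise $\rho_x<b_+\le\rho_y$, so $|\rho_y-a_+|\le\max(\delta,\rho_y-\rho_x)$. The case of $A^c$ is symmetric. These pairs contribute at least $-\frac\alpha2\delta^2|D|$ to $X$.

*Crossing pairs.* If $x\in A$ and $y\notin A$, then $(\rho_x-\rho_y)^2\ge(\rho_x-\rho_c)^2+(\rho_y-\rho_c)^2$. For $x$, and likewise for $y$,
$$(\rho_x-\rho_c)^2-(\tilde\rho_x-\rho_{\sigma_x})^2\ge\begin{cases}\Delta^2/4-\Delta\zeta,&x\notin D,\\ \Delta^2/16-\zeta^2,&x\in D\setminus D_0,\\ -\zeta^2,&x\in D_0.\end{cases}$$
The first two bounds are at least $\zeta^2$. Since $\sum J_z\le1$, these pairs contribute at least $\alpha\zeta^2(\operatorname{Per}A-|D_0|)$.

*Cells of $D$.* The choice of $a_\pm$ gives $W(\rho_x)-W(a_x)\ge\alpha\delta|\rho_x-a_x|\ge\alpha\delta^2$. For deep cells, (11) improves this to $\alpha\delta^2+\alpha\zeta^2$. Passing to $\widetilde W$ loses at most $c$ per cell.

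Adding the three contributions gives
$$X\ge\alpha\zeta^2\operatorname{Per}A+(\tfrac\alpha2\delta^2-c)|D|\ge cS .$$

**Step 2: Chebyshev's inequality.** Put
$$\Theta=(t_+-t)\big((\rho_+-\eta)|A|-M_A\big)+(t_--t)\big((\rho_-+\eta)|A^c|-M_{A^c}\big).$$
By (ii) and Step 1, the function $G=cS-X+\Theta$ is nonpositive on $E(A,D)$.

The pairs occurring in $X$ have total $J$-weight at most $S$. So the Lipschitz constants of $X$ satisfy $L_x\le C$ and $\sum L_x\le CS$. In the quantum case, $\beta$ is bounded because $T_*>0$. Lemmas 3 and 6 therefore give
$$\tau^{-1}\log\mu_t(E(A,D))\le\mathsf P_\Lambda(H-tM+G)-|\Lambda|p(t)+o(1)S.\tag{12}$$

**Step 3: replacing the cells of $D$.** Put $\Phi=\Phi_A^++\Phi_{A^c}^-$. By Lemma 6,
$$\Phi=H-tM+\Theta+Q^A(\rho)-Q(\rho)+o(1)S .$$
Obtain $\Phi'$ from $\Phi$ by replacing $Q^A(\rho)$ with $Q^A(\tilde\rho)$ and deleting all terms $h_x$, $\psi_{xy}$ and $t_\pm\rho_x$ with $x\in D$. Then $\Phi'$ depends only on the cells outside $D$.

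Use (3), $t_\pm=o(1)$, and the fact that $Q^A$ is $K$-Lipschitz in each variable. For all admissible configurations,
$$H-tM+G\ge\Phi'+\sum_{x\in D}\big(h_x-\widetilde W(\rho_x)+W(a_x)\big)+(c-o(1))S,$$
$$\Phi\le\Phi'+\sum_{x\in D}\big(h_x+K|\rho_x-a_x|\big)+o(1)S .$$

In the first inequality, cut out the cells of $D$ and apply the upper bound of Lemma 4. In the second, glue them in and apply its lower bound. At most $3^d|D|$ cells are involved in the gluing. We obtain
$$\mathsf P_\Lambda(H-tM+G)\le\mathsf P_{\Lambda\setminus D}(\Phi')-\sum_{x\in D}W(a_x)-(c-o(1))S\le\mathsf P_\Lambda(\Phi)-(c-o(1))S .$$

Finally, cut between $A$ and $A^c$ and use (10):
$$\mathsf P_\Lambda(\Phi)\le|\Lambda|p(t)+(2K\eta+o(1))S .$$
Insert these bounds into (12). Since $2K\eta<c/4$, the proposition follows. ∎

## 6. Intermediate densities are unlikely

**Proposition 9.** *Uniformly in $t\in[t_-,t_+]$,*
$$\mu_t\Big(\rho_-+\frac\eta2\le\frac M{|\Lambda|}\le\rho_+-\frac\eta2\Big)=o(1).$$

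*Proof.* Put $C_1=1+\Delta\sum_{j\ge1}j^d2^{-j}$. Fix $\theta\in(0,1)$ with $C_1\theta\le\eta^2/(4\Delta)$. By (6), (7) and Markov's inequality, the bound
$$\sum_x|\rho_x-\rho_{\sigma_x}|\le\theta|\Lambda|\tag{13}$$
fails with probability $o(1)$. Consider a configuration that satisfies (13) and has $M/|\Lambda|$ in the stated interval. We will place it in an event $E(A,D)$, with $(A,D)$ drawn from a small family.

**Choosing a size threshold.** A *wall* is a nearest-neighbor edge whose endpoints have opposite signs. A *defect* is an intermediate cell or an endpoint of a wall. A *contour* is a nearest-neighbor connected component of the set of cells within distance $r$ of a defect.

The *width* of a contour is the smallest side of a cube of cells containing it. A contour of width $j$ has at least $j$ cells, since its coordinate projections are connected.

Let $\nu_j$ be the number of contours of width at least $j$. Let $k$ be the least $j\in\{1,\dots,(n-1)/2\}$ such that
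$$\nu_j\ge\theta2^{-j}|\Lambda|.\tag{14}$$
If there is none, put $k=(n-1)/2$; then $\nu_k=0$ by the choice of $n$. Call a contour *small* if its width is less than $k$, and *large* otherwise. Let $U$ be the union of the large contours.

**Erasing small contours.** Every unit lattice square has an even number of walls, all belonging to the same contour. So the walls of a given small contour $\Gamma$ meet every unit square an even number of times.

Lift a minimal cube containing $\Gamma$ to $\mathbb Z^d$. The cycles of $\mathbb Z^d$ are generated by unit squares, and the complement of a cube is connected because $d\ge2$. Hence the walls of $\Gamma$ form the edge boundary of a subset $I_\Gamma$ of this cube.

Flip the signs in $I_\Gamma$, successively for each small contour $\Gamma$, and call the result $\sigma'$. Let $A=\{\sigma'=+\}$, and let $D$ be the set of intermediate cells in $U$. The boundary edges of $A$ are exactly the walls in $U$.

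A large contour is connected and contains no boundary edge of $I_\Gamma$. It cannot lie inside $I_\Gamma$, because its width is at least $k$. It is therefore disjoint from $I_\Gamma$, and so $\sigma'=\sigma$ on $U$. Every cell mentioned in condition (i) is within distance $r$ of a defect in $U$, and so belongs to $U$. Thus (i) holds.

By the minimality of $k$,
$$\sum_\Gamma|I_\Gamma|\le\sum_{j<k}j^d\nu_j\le\theta|\Lambda|\sum_{j\ge1}j^d2^{-j}.$$
Together with (13), this gives
$$\sum_x|\rho_x-\rho_{\sigma'_x}|\le\frac{\eta^2}{4\Delta}|\Lambda|\le\frac\eta4|\Lambda|.\tag{15}$$
The assumption on $M$ now forces $|A|,|A^c|\ge\eta|\Lambda|/(4\Delta)$. The left side of (15) is then at most $\eta\min(|A|,|A^c|)$, which proves (ii).

Since $A$ and $A^c$ are nonempty, so is $U$. Hence (14) holds for $j=k$.

**Counting.** We count the possible pairs $(A,D)$ with $|U|=u$.

* Since $k\nu_k\le u$, there are at most $u^2$ choices of $(k,\nu_k)$.
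* Choose one root in each large contour. By (14), the number of possible root sets is at most
$$\binom{|\Lambda|}{\nu_k}\le(\mathrm e\,2^k/\theta)^{\nu_k}\le(2\mathrm e/\theta)^u .$$
* Given the roots, a breadth-first search determines $U$ from at most $2du$ binary answers.
* There are at most $4^u$ choices of $(A\cap U,D)$. These determine $A$, because all boundary edges of $A$ lie in $U$ and $U\ne\emptyset$.

Thus there are at most $C^u$ pairs. Each of them satisfies
$$u\le(2r+1)^d\big(|D|+q(A)\big)\le Cr^dS .$$
By Proposition 8, the total probability is at most
$$\sum_{u\ge1}C^u\exp\Big(-\frac{c\tau u}{2Cr^d}\Big).$$
This is $o(1)$, since $\tau/r^d=\beta(\ell/r)^d\to\infty$. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* By (6), (7) and Proposition 9, there is $t_0\in(0,\eta)$ such that the following hold for $(\gamma,T)$ close to $(0,T_*)$ and all allowed $n$:

* $|t_\pm|\le t_0/2$;
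* $\rho_--\eta\le p'(t)\le\rho_++\eta$ for $|t|\le t_0$;
* the probability in Proposition 9 is at most $1/2$.

Fix such $\gamma$ and $T$, and let $n\to\infty$. Then
$$p(t)\to p_\infty(t):=P_\gamma(T,\lambda_*+t)-p_*.$$
To see this, cut out a cube of $(n-1)^d$ cells and replace the torus interactions in it by Euclidean ones. By Lemma 3 and (1), this changes $\mathsf P$ by $O(n^{d-1})$.

Pass to a subsequence along which $t_\pm\to t_\pm^\infty$. The functions $p$ are uniformly Lipschitz. So, by (7), $\rho_\pm\mp\eta$ is a subgradient of $p_\infty$ at $t_\pm^\infty$.

Suppose $t_-^\infty<t_+^\infty$. Choose $t$ strictly between them at which $p_\infty$ is differentiable. Then $p_\infty'(t)\in[\rho_-+\eta,\rho_+-\eta]$. Since the particle number is conserved,
$$\mu_t(e^{\tau sM})=e^{\tau|\Lambda|(p(t+s)-p(t))}.$$
Chernoff's bound shows that $M/|\Lambda|\to p_\infty'(t)$ in probability. This contradicts the bound $1/2$ above.

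Hence $t_-^\infty=t_+^\infty$. At $\lambda_\gamma=\lambda_*+t_\pm^\infty$, the subdifferential of $P_\gamma(T,\cdot)$ contains $[\rho_-+\eta,\rho_+-\eta]$ and is contained in $[\rho_--\eta,\rho_++\eta]$. This proves the statement about the pressure.

For the classical Gibbs measures we use three standard facts about hard-core potentials satisfying (1); see [R1].

* Translation-invariant Gibbs measures exist at every $\lambda$.
* Their densities are subgradients of the pressure.
* If $\lambda_j\to\lambda$, such measures have a subsequence converging locally to a Gibbs measure at $\lambda$.

Take $\lambda_j\uparrow\lambda_\gamma$ and $\lambda_j\downarrow\lambda_\gamma$. The hard core bounds local particle numbers, so the densities converge, and their limits are the one-sided derivatives. ∎

*Proof of Corollary 2.* (a) Take $v=0$, $\alpha=1$, $\gamma=1/R$, and let $J$ be the normalized indicator of the unit ball. Then $P^{\rm ref}(0,\lambda)=\rho_{\rm cp}\max(\lambda,0)$, where $\rho_{\rm cp}>0$ is the close-packing density. So $f_0$ is zero on $[0,\rho_{\rm cp}]$ and infinite elsewhere.

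For $\lambda_*=-\rho_{\rm cp}/2$ we get $W(\rho)=\frac12\rho(\rho_{\rm cp}-\rho)$ on this interval, with exactly two minimizers. Apply Theorem 1 at $T_*=0$. Then multiply energies and temperature by the volume of the ball of radius $R$.

(b) The function $f_T$ is finite on an interval of positive length, as one sees by placing particles in well-separated unit cubes. So $f_T-\frac\alpha2\rho^2$ is non-convex for large $\alpha$. Whenever it is non-convex, its convex envelope has a supporting line that touches it at two or more points.

It remains to exclude three or more points. Consider the finite convex function
$$F(\lambda,\alpha)=\max_\rho\big(\lambda\rho+\tfrac\alpha2\rho^2-f_T(\rho)\big)$$
on $\mathbb R^2$. Each maximizer $\rho$ gives a subgradient $(\rho,\rho^2/2)$. Three such points are not collinear, so three maximizers give a subdifferential with nonempty interior. The interiors of the subdifferentials at distinct points are disjoint. Hence this occurs for only countably many pairs $(\lambda,\alpha)$. Theorem 1 applies to all other $\alpha$ for which non-convexity holds.

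(c) Here $f_T=Tf_1$. Apply the argument of (b) to $f_1$, with parameter $\alpha/T$. ∎

## 8. Proof of Lemma 3 for bosons and fermions

We use the factorization of Fock space over disjoint regions. All traces are finite, by Neumann bracketing into cubes and the hard-core bound on the particle number.

**Jensen.** These statements are the min–max principle and the Peierls–Bogoliubov inequality.

**Cutting.** The form domain of $\mathcal K_B$ embeds isometrically into that of $\sum_i\mathcal K_{B_i}$, preserving the form. Apply min–max.

**Gluing.** We use IMS localization in Fock space, as in [HLS]. Let $\Sigma_i$ be the union of the shells of the $q_i$ touching cells in $B_i$. On the region occupied by $B_i$, choose functions $\chi,\chi'$ with $\chi^2+\chi'^2=1$ and gradients bounded by a constant. Require $\chi=0$ within distance $1/2$ of the other $B_j$, and $\chi=1$ at distance at least $1$ from them. Then $\chi'$ and both gradients vanish outside $\Sigma_i$.

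The second quantization of $\psi\mapsto\chi\psi\oplus\chi'\psi$ is an isometry into the tensor product of the Fock spaces of $B_i$ and $\Sigma_i$. It sends an $N$-particle function $\psi$ to the components
$$\binom Nk^{1/2}\prod_{j\le k}\chi(\xi_j)\prod_{j>k}\chi'(\xi_j)\;\psi(\xi_1,\dots,\xi_N),\qquad0\le k\le N .$$
The hard-core condition holds in each factor.

Since $\chi\nabla\chi+\chi'\nabla\chi'=0$, the kinetic energy increases by the expectation of
$$\hbar^2\sum_j\big(|\nabla\chi|^2+|\nabla\chi'|^2\big)(\xi_j)\le C|\Sigma_i|.$$
Evaluating $\Phi_i$ on the first factor alone changes its expectation by at most $\epsilon q_i$. Neumann bracketing into unit cubes bounds the kinetic partition function of the second factor by $C^{|\Sigma_i|}$. By min–max,
$$e^{\tau\mathsf P_{B_i}(\Phi_i)}\le Z_i^\circ\exp\big(C(1+\beta)|\Sigma_i|+\tau\epsilon q_i\big).$$
Here $Z_i^\circ$ is the partition function restricted to wave functions with no particle within distance $1/2$ of the other $B_j$.

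Symmetrized or antisymmetrized products of these wave functions lie in the form domain of $\mathcal K_B$. Hence $\prod_iZ_i^\circ\le\exp\big(\tau\mathsf P_B(\sum\Phi_i)\big)$. Since $|\Sigma_i|\le2d\ell^{d-1}q_i$, gluing follows.

The same localization along the whole boundary of a cube shows that its Neumann and Dirichlet log partition functions differ by at most a surface term.

**Averaging.** Let $\varrho$ be the Gibbs state on $\Lambda$ for $\bar\Phi$. It is invariant under cell translations and commutes with $N$. Let $\mathcal S(B)$ be the entropy of its restriction to $B$. This is finite, because the restriction has finite kinetic energy.

Strong subadditivity states that
$$\mathcal S(B\cup B')+\mathcal S(B\cap B')\le\mathcal S(B)+\mathcal S(B').$$
See [LR], and [AM, HLS] for fermions. Order the cells. Then
$$\mathcal S(B+z)\ge\sum_{x\in B+z}\big[\mathcal S(\{y\le x\})-\mathcal S(\{y<x\})\big].$$
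Summing over $z$ gives Shearer's inequality $|\Lambda|\mathcal S(B)\ge|B|\mathcal S(\Lambda)$.

The restricted state satisfies the hard-core condition. Its Neumann kinetic energy is the integral over $B$ of the kinetic energy density of $\varrho$. By translation invariance, this is the fraction $|B|/|\Lambda|$ of the total. Likewise $\mu_{\bar\Phi}(\Phi)=\frac{|B|}{|\Lambda|}\mu_{\bar\Phi}(\bar\Phi)$. Inserting the restricted state into the Gibbs variational principle for $\mathsf P_B(\Phi)$ proves the claim.

**Chebyshev.** Put $\mathcal H=\beta\mathcal K_\Lambda+\tau\Phi$. We first show that, for a bounded symmetric Lipschitz function $F$ of the positions,
$$\operatorname{Tr}(e^Fe^{-\mathcal H})\le\operatorname{Tr}e^{-\mathcal H'},\qquad\mathcal H'=\mathcal H-F-\tfrac14\beta\hbar^2\|\nabla F\|_\infty^2.\tag{16}$$
The norm is taken over admissible configurations. The proof uses Davies's method of exponential weights [Da].

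Let $Y_s=e^{sF/2}e^{-s\mathcal H/2}$ and $\psi_s=Y_s\psi$. For real Lipschitz $\varphi$,
$$\operatorname{Re}\langle\nabla(e^\varphi\psi),\nabla(e^{-\varphi}\psi)\rangle=\|\nabla\psi\|^2-\|\psi\nabla\varphi\|^2 .$$
Applying this to $\psi_s$ with $\varphi=sF/2$ gives, in the sense of forms,
$$\frac d{ds}\|\psi_s\|^2\le-\langle\psi_s,\mathcal H'\psi_s\rangle,\qquad0<s\le1 .$$

Let $E_1\le E_2\le\cdots$ be the eigenvalues of $\mathcal H'$. Consider the Gram determinant of $k$ linearly independent vectors evolving under $Y_s$. At any given $s$, we may compute its logarithmic derivative in a basis that is orthonormal at that $s$. By the last inequality and Ky Fan's principle, this derivative is at most $-(E_1+\dots+E_k)$.

The singular values $s_j$ of $Y_1$ therefore satisfy $\prod_{j\le k}s_j^2\le\prod_{j\le k}e^{-E_j}$ for all $k$. Weak log-majorization gives $\sum s_j^2\le\sum e^{-E_j}$, which is (16).

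It remains to smooth $G$. Let $\varphi_x$ be the convolution of the indicator of cell $x$ with that of $[-\frac12,\frac12]^d$. These functions form a Lipschitz partition of unity. Obtain $\widehat G$ from $G$ by replacing each $\rho_x$ with $\ell^{-d}\sum_j\varphi_x(\xi_j)$, truncating the arguments of $g$ to $[0,\bar\rho]$.

The function $\varphi_x$ differs from the indicator only near the boundary of cell $x$, where there are $O(\ell^{d-1})$ particles. The function $\sum_{x\in A}\varphi_x$ differs from the indicator of $A$ only in the shells of the $q(A)$ touching cells. With $S'=\sum L_x+Lq(A)$, it follows that
$$|\widehat G-G|\le CS'/\ell,\qquad|\nabla\widehat G|^2\le CL\,\ell^{-d-1}S' .$$
Now use $1_E\le e^{-\tau G}$ and apply (16) with $F=-\tau\widehat G$. After taking logarithms and dividing by $\tau$, the total error is at most $C(1+\beta^2L)S'/\ell$. ∎
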